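\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{The generalized Ramanujan-Nagell equation with many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for given primes $p_1,\ldots,p_r$ and all but finitely many $D>0$ prime to them, the equation $x^2+D=2^ep_1^{k_1}\cdots p_r^{k_r}$ with $e\in\{0,2\}$ has at most $3r-1$ solutions. For $r=2$ it has at most four, which is best possible. We also bound the number of solutions of Thue-Mahler equations by a polynomial in the degree and in $r$, apart from finitely many classes of forms of each degree. Finally, from the recently announced inequality of Vojta, we deduce that the bound four holds for every $r$ once $|D|>(p_1\cdots p_r)^C$.
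\end{abstract}

\section{Introduction}

Ramanujan asked for the solutions of $x^2+7=2^n$, and Nagell \cite{Nag} proved that there are exactly five. The analogous equations with one prime are now well understood, through the work of Ap\'ery \cite{Ape}, Beukers \cite{Beu}, Bugeaud and Shorey \cite{BS} and others. In particular, $x^2+D=p^n$ with $D>0$ and $p\nmid D$ has at most two solutions unless $(p,D)=(2,7)$.

Much less is known for several primes. Let $p_1,\ldots,p_r$ be distinct primes, let $D\neq0$ be prime to them, and consider
\begin{equation}\label{RN}
x^2+D=2^ep_1^{k_1}\cdots p_r^{k_r},\qquad x,k_1,\ldots,k_r\geq0,\quad e\in\{0,2\}.
\end{equation}
We count solutions by the value of $x$. Evertse \cite{Ev84} proved that there are at most $3\times7^{4r+6}$ solutions with $e=0$. For $r=2$ and $D>0$, Yamada \cite{Yam} extended Beukers' hypergeometric method and obtained the bound $63$.

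Equation (\ref{RN}) reduces to a Thue-Mahler equation
\begin{equation}\label{TM}
F(x,y)\in\Z_S^*,\qquad x,y\in\Z,\quad\gcd(x,y)=1.
\end{equation}
Here $S=\{\infty,p_1,\ldots,p_r\}$, $s=r+1$, $\Z_S=\Z[1/(p_1\cdots p_r)]$, and $F\in\Z_S[X,Y]$ is a binary form of degree $n\geq3$ with nonzero discriminant. We regard solutions as points $x/y\in\PP^1(\Q)$. Forms are called equivalent if they differ by a substitution in $\mathrm{GL}_2(\Z_S)$ and a factor in $\Z_S^*$. The classical bounds are again exponential in $s$, for example Evertse's bound $(5\times10^6n)^s$ for irreducible $F$ \cite{Ev97}. Erd\H{o}s, Stewart and Tijdeman \cite{EST} showed that no bound polynomial in $s$ holds for all forms.

When the primes are fixed, one expects equations with many solutions to be rare. Building on \cite{EGST}, Evertse and Gy\H{o}ry \cite{EG} proved that only finitely many classes of forms with given degree and \emph{given splitting field} have more than two solutions. This does not cover (\ref{RN}), since $\Q(\sqrt{-D})$ moves with $D$. In this paper we let the field move and still remove the exponential dependence on the number of primes.

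\begin{thm}\label{thm1}
Let $p_1,\ldots,p_r$ be given. Apart from finitely many $D$, (\ref{RN}) has at most $3r-1$ solutions if $D>0$, and at most $3r+2$ if $D<0$. If $r=2$, it has at most four solutions for all but finitely many $D>0$.
\end{thm}

The number four cannot be lowered. Let $p\geq5$ be prime, and take $A=3^k$, $B=p^l$ with $k,l\geq1$ and $A<B<3A$. Then $D=8AB-4A^2-B^2>3A^2$ is prime to $3p$, and
\[
x=2A+B,\ |2A-B|,\ 2B-2A,\ 4A-B
\]
give $x^2+D=12AB,\ 4AB,\ 3B^2,\ 12A^2$, respectively.

\begin{thm}\label{thm2}
There is an absolute constant $C$ such that, for any given $S$ and $n\geq3$, (\ref{TM}) has at most $(ns)^C$ solutions unless $F$ lies in one of finitely many equivalence classes.
\end{thm}

The usual gap principles compare two solutions which are close at the same places. They therefore need exponentially many classes of solutions. We instead apply the Subspace Theorem to the whole tuple of solutions. This leads to the following gap principle, in which the points being approximated are arbitrary and may depend on $Q$. We write $H$ for the height and $\dist_v$ for the chordal distance.

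\begin{thm}\label{thm3}
For $0<\eps\leq1$ there is a constant $C(\eps)$ with the following property. Let $Q\geq Q_0(S,\eps)$, and for $v\in S$ let $\mathcal A_v\subset\PP^1(\overline{\Q}_v)$ consist of at most three points. Then at most $(2s)^{C(\eps)}$ rational numbers $z$ satisfy
\[
H(z)\leq Q,\qquad\prod_{v\in S}\dist_v(z,\mathcal A_v)\leq H(z)^{-2}Q^{-\eps}.
\]
\end{thm}

These three theorems use only classical results. A proof of Vojta's truncated height inequality has recently been announced; we take its statement from Prunescu and Negulescu \cite[Theorem 3.2]{PN}. It is natural to expect bounds independent of $r$ from it, and for (\ref{RN}) we determine the exact one. We have not verified the announced proof, and use the inequality only for the next theorem.

\begin{thm}\label{thm4}
Vojta's inequality, in the form (V) of Section \ref{sec6}, implies that there is an absolute constant $C$ such that (\ref{RN}) has at most four solutions whenever $|D|>(p_1\cdots p_r)^C$.
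\end{thm}

A power of $p_1\cdots p_r$ is needed here: take $D>0$ prime to $30$, together with the primes dividing $\prod_{x=1}^5(x^2+D)$. We note that the exceptional sets in Theorems \ref{thm1} and \ref{thm2} are ineffective, that the exponent in Theorem \ref{thm2} is very large, and that we give no new bound for the exceptional equations.

In Section 2 we put the Subspace Theorem into a convenient form. Section 3 contains the gap argument for (\ref{RN}), and Section 4 the stronger one needed for Theorem \ref{thm3}. In Section 5 we apply Theorem \ref{thm3} to (\ref{TM}), and in Section 6 we classify parametric families with five solutions. The proofs are completed in Section 7.

\section{The Subspace Theorem along a sequence}

For a place $w$ of a number field $L$, let $|\cdot|_w$ extend a standard absolute value of $\Q$, and put $d_w=[L_w:\Q_w]/[L:\Q]$. Let $\|\cdot\|_w$ be the maximum norm for finite $w$ and the Euclidean norm for infinite $w$. Put $h(P)=\sum_wd_w\log\|P\|_w$ and $H=e^h$, identifying $z$ with $(z,1)$. Writing $[P,P']$ for the determinant, we set
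\[
\dist_w(P,P')=\frac{|[P,P']|_w}{\|P\|_w\|P'\|_w}\leq1.
\]
For distinct points of $\PP^1(L)$, the product formula gives
\begin{equation}\label{PF}
-\sum_wd_w\log\dist_w(P,P')=h(P)+h(P').
\end{equation}

We use the theorem of Schmidt and Schlickewei \cite[Section 7.2]{BG}. For $v\in S$, extend $|\cdot|_v$ to $\overline{\Q}$, and let $L_{v,1},\ldots,L_{v,M}$ be independent linear forms in $M\geq2$ variables with algebraic coefficients. Then, for $\eps>0$, the nonzero $\mathbf x\in\Z_S^M$ with $\prod_{v,i}|L_{v,i}(\mathbf x)|_v<H(\mathbf x)^{-\eps}$ lie in finitely many proper subspaces of $\Q^M$.

Fix a nonprincipal ultrafilter on the indices $\nu=1,2,\ldots$. Limits and the words ``almost all'' refer to it. Let $Q_\nu\to\infty$. Let $\K$ be the field of sequences $z=(z_\nu)$ of rationals with $h(z_\nu)=O(\log Q_\nu)$, two sequences being identified if they agree for almost all $\nu$. Define $\K_E$ in the same way for the real field $E=\Q(\sqrt{p_1},\ldots,\sqrt{p_r})$. Elements of $\K$ which are linearly independent over $\Q$ remain so over $E$. For $v\in S$ put
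\[
o_v(z)=-\lim\frac{\log|z_\nu|_v}{\log Q_\nu}.
\]
This is a non-archimedean valuation of $\K_E$, trivial on $E$, even for $v=\infty$. We call $z\in\K$ \emph{integral} if almost all $z_\nu$ lie in $\Z_S$, and a \emph{unit} if almost all lie in $\Z_S^*$. A unit satisfies $\sum_vo_v(z)=0$.

\begin{lem}\label{SD}
Let $Y\subset\K$ be a $\Q$-vector space spanned by finitely many integral elements. For each $v\in S$, let $B_v$ be a basis of its $E$-span $EY$. Then
\[
\sum_{v\in S}\sum_{b\in B_v}o_v(b)\leq0.
\]
\end{lem}
\begin{proof}
For $\dim Y=1$ this is the product formula. Otherwise, let $\mathbf x$ be a basis of integral elements, and write the members of $B_v$ as $L_{v,i}(\mathbf x)$. Suppose that the sum is positive. Since $h(\mathbf x_\nu)=O(\log Q_\nu)$, almost all $\mathbf x_\nu$ satisfy the inequality of the Subspace Theorem for some fixed $\eps>0$. Hence almost all of them lie in one proper subspace, contrary to the independence of $\mathbf x$.
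\end{proof}

As in the method of Corvaja and Zannier \cite{CZ}, we shall often choose $B_v$ adapted to the filtration defined by $o_v$.

\section{A linear gap argument}

Condition (\ref{design}) below is an analogue of the subspace design property in coding theory. The partition along a flag in the next proof is taken from Chen and Zhang \cite{ChZ}. The signs require an additional argument in dimension two.

\begin{lem}\label{lin}
Let $Y$ be a finite-dimensional $\Q$-vector space and $R$ a nonempty finite set. For $v\in R$, let $Y_v(\tau)$, $\tau>0$, be a decreasing family of subspaces such that
\begin{equation}\label{design}
\sum_{v\in R}\int_0^\infty\dim(U\cap Y_v(\tau))\,d\tau\leq\dim U
\end{equation}
for every subspace $U$. Let $y_1,\ldots,y_m\in Y$ be nonzero and distinct up to sign. Suppose that there are signs $\sigma_{v,i}$ and weights $w_{v,i}\geq0$, with $\sum_vw_{v,i}=2$, such that
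\begin{equation}\label{close}
\sigma_{v,i}y_i-\sigma_{v,k}y_k\in Y_v(\tau)\quad\text{for }0<\tau\leq\min(w_{v,i},w_{v,k}).
\end{equation}
Then at most $|R|$ indices have some weight greater than $1$, and there are at most $2|R|-2$ other indices.
\end{lem}
\begin{proof}
Applying (\ref{design}) to the line spanned by the vector in (\ref{close}), we get $\min(w_{v,i},w_{v,k})\leq1$ for $i\neq k$. This proves the first assertion.

Write $\omega=(v,\tau)$, and let $\int$ stand for $\sum_v\int d\tau$. For a nonempty set $I$ of indices, put $I_\omega=\{i\in I:w_{v,i}\geq\tau\}$. Let $d_\omega(I)$ be the dimension spanned by the differences of the points $\sigma_{v,i}y_i$, $i\in I_\omega$. If $\rho$ is the dimension spanned by the $y_i$, $i\in I$, then $\int d_\omega(I)\leq\rho$. We claim that
\begin{equation}\label{fI}
f(I):=\int(|I_\omega|-1)_+\leq\tfrac32|I|-1.
\end{equation}

If $\rho=1$, then $f(I)\leq(|I|-1)\int d_\omega(I)\leq|I|-1$.

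If $\rho=2$, we prove the stronger inequality
\begin{equation}\label{plane}
f(I)-\int d_\omega(I)\leq\tfrac32(|I|-2).
\end{equation}
The integrand on the left is $0$ if $d_\omega=0$, and is at most $|I|-2$ always. If there are $\omega$ with $d_\omega=1$, choose one, $\omega_0$, with $|I_{\omega_0}|$ maximal. Call $\omega$ special if $d_\omega=1$ and its line is parallel to that of $\omega_0$. By (\ref{design}), the special $\omega$ have measure at most $1$. If $d_\omega=1$ and $\omega$ is not special, then $|I_\omega\cap I_{\omega_0}|\leq2$, because a line meets a nonparallel line and its negative in at most two points. Hence $|I_\omega|-2\leq(|I|-2)/2$. Thus the integrand is at most $(d_\omega+1)(|I|-2)/2$ for special $\omega$, and at most $d_\omega(|I|-2)/2$ otherwise. This gives (\ref{plane}).

If $\rho\geq3$, choose a flag $U_2\subset\cdots\subset U_\rho$ with $\dim U_a=a$, each member spanned by some of the $y_i$, $i\in I$. Put
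\[
I^2=\{i\in I:y_i\in U_2\},\qquad I^a=\{i\in I:y_i\in U_a\setminus U_{a-1}\}\quad(a\geq3).
\]
Suppose that $I_\omega$ meets $b\geq1$ of these parts. Differences between the lowest part met and each of the others are independent modulo $U_2$. Hence $d_\omega(I)\geq d_\omega(I^2)+b-1$, and
\[
f(I)\leq f(I^2)-\int d_\omega(I^2)+\sum_{a\geq3}f(I^a)+\rho.
\]
Now (\ref{fI}) follows from (\ref{plane}) by induction on $|I|$.

If all weights of the indices in $I$ are at most $1$, then $f(I)\geq2|I|-|R|$. So (\ref{fI}) gives $|I|\leq2|R|-2$.
\end{proof}

\begin{lem}\label{quad}
Suppose that (\ref{RN}) has $m$ solutions $x_1,\ldots,x_m$ along a sequence of $D$ of constant sign with $|D|\to\infty$. Then there are a space $Y$, nonzero vectors $y_1,\ldots,y_m$, signs, and weights with $\sum_vw_{v,i}=2$, which satisfy (\ref{design}) and (\ref{close}) for $R=S$. If $D>0$, all $w_{\infty,i}$ vanish. At most one pair $i\neq k$ has $y_i=\pm y_k$, and for such a pair $y_k\in Y_\infty(1)$.
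\end{lem}
\begin{proof}
Put $u_i=x_i^2+D$ and $t_i=\sqrt{u_i}$. For almost all $\nu$ we have $t_i=c_i\mu_i$, with $c_i\in E^*$ fixed and $\mu_i\in\Z_S^*$.

We first show that $\log u_i=O(\log|D|)$. Otherwise take $Q=t_i$. Since $x_i-t_i=-D/(x_i+t_i)$, we get $o_\infty(x_i-t_i)=1$, while $o_\infty(\mu_i)=-1$. So $x_i\notin\Q\mu_i$. The basis $\{x_i-t_i,\mu_i\}$ at $\infty$ and the basis $\{x_i,\mu_i\}$ at the primes then contradict Lemma \ref{SD}.

We may therefore take $Q=|D|^{1/2}$. Call $i$ large if $o_\infty(t_i)<-1$, and small otherwise. Let $Y_0$ be the $\Q$-span of the $\mu_i$ with $i$ large, and choose a basis $B_0$ among these units. Then
\begin{equation}\label{Y0}
o_\infty(b)<-1\quad\text{for every nonzero }b\in EY_0.
\end{equation}
Indeed, at $\infty$ only, replace a suitable $\mu\in B_0$ by $b$. Lemma \ref{SD} gives $o_\infty(b)\leq o_\infty(\mu)$.

Put $\xi_i=x_i-t_i$ for large $i$ and $\xi_i=x_i$ for small $i$, so that $o_\infty(\xi_i)\geq-1$. Let $Y=(Y_0+\sum\Q x_i)/Y_0$, and let $y_i$ be the class of $x_i$. Let $Y_v(\tau)$ consist of the classes having a representative $b$ modulo $EY_0$ with $o_v(b)\geq\tau$ if $v$ is finite, and with $o_\infty(b)\geq\tau-1$ if $v=\infty$. Then $Y_v(0)=Y$. Given $U\subset Y$, take for each $v$ a basis adapted to this filtration, choose optimal representatives, and adjoin $B_0$. Lemma \ref{SD} gives (\ref{design}).

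Put $w_{p,i}=o_p(u_i)$ and $w_{\infty,i}=\max(0,2+o_\infty(u_i))$. The latter vanishes if $D>0$. The sum over $S$ is at least $2$, and we shall decrease the weights to make it exactly $2$.

To check (\ref{close}), use $(x_i-x_k)(x_i+x_k)=u_i-u_k$. At a prime $p$, take $k$ of maximal weight. If $w_{p,i}>0$, then $o_p(x_i)=0$, since $p\nmid D$. So one factor has valuation $0$, and the other has valuation at least $w_{p,i}$. This determines $\sigma_{p,i}$. At $\infty$ take all signs positive. If both weights are positive, then $o_\infty(x_i+x_k)=-1$, and (\ref{close}) follows.

If $y_i=0$, then $\xi_i=0$ by (\ref{Y0}). This forces $x_i=0$ and $D\mid4$, which is impossible. Similarly $y_i=\pm y_k$ implies $\xi_i=\pm\xi_k$. Both $x$ and $|D|/(x+\sqrt{x^2+D})$ are strictly monotonic in $x$, so one index, say $i$, is large and the other is small. Then
\[
u_k=\xi_i^2+D=-2t_i\xi_i,\qquad u_k^2=4u_ix_k^2.
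\]
Hence $x_k$ divides $u_k$, and so divides $\gcd(u_k,D)$, which divides $4$. Thus $x_k$ is constant and $y_k\in Y_\infty(1)$. There cannot be two constant solutions, since $u-u'=c\neq0$ has only finitely many solutions in integers composed of given primes. As $k$ determines $i$, there is at most one such pair.
\end{proof}

\section{Growth of vector spaces and the stronger gap principle}

We begin with a lemma of linear algebra. Its greedy selection resembles the choice of fingerprints in the container method of combinatorics.

\begin{lem}\label{finger}
Let $o_1,\ldots,o_N$, $N\geq2$, be real valuations of a field of characteristic zero, trivial on $\Q$. Let $W\neq0$ be a finite-dimensional $\Q$-subspace on which they are nonnegative. Let $B_l>0$ satisfy
\[
\dim\{f\in W:o_l(f)\geq B_l\}\leq\tfrac14\dim W.
\]
Then, for $\delta>0$, the elements $g$ with $\dim(W\cap gW)\geq\frac12\dim W$ fall into at most $N^{C(\delta)}$ classes such that $|o_l(g)-o_l(g')|\leq\delta B_l$ for all $l$ whenever $g,g'$ lie in one class.
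\end{lem}
\begin{proof}
Rescale so that $B_l=1$, and divide all dimensions by $\dim W$. Put $K=\lceil4/\delta\rceil$, $\eta_0=1/8$ and $\eta_a=\eta_{a-1}^2/4$. Let $\mathcal X$ be the family of the subspaces $\{f\in W:o_l(f)\geq c/K\}$ for $1\leq l\leq N$ and $c=0,\ldots,K$.

Let $U\subset W$ have dimension at least $1/2$. Let $\mathcal X_a(U)$ consist of those $X\in\mathcal X$ for which $U\cap X$ has codimension at most $\eta_a$ in $U$. For $1\leq a\leq K$ we select $\Phi_a(U)\subset\mathcal X_a(U)$ as follows. Start with $Z=W$. As long as some $X\in\mathcal X_a(U)$ satisfies $\dim Z-\dim(Z\cap X)>\sqrt{\eta_a}$, select it and replace $Z$ by $Z\cap X$. This stops after at most $\eta_a^{-1/2}$ steps.

Suppose that $\Phi_a(U)=\Phi_a(U')$, with final intersection $Z$. Then $U'\cap Z$ has codimension at most $\eta_a\cdot\eta_a^{-1/2}$ in $U'$. Intersecting further with any $X\in\mathcal X_a(U)$ loses at most $\sqrt{\eta_a}$. Since $2\sqrt{\eta_a}=\eta_{a-1}$, we obtain
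\begin{equation}\label{incl}
\mathcal X_a(U)\subset\mathcal X_{a-1}(U').
\end{equation}

Let $q_{l,a}(U)$ be the largest real $\tau$ for which $\{f\in U:o_l(f)\geq\tau\}$ has codimension at most $\eta_a$ in $U$. It lies in $[0,1)$. Put $q_l(U)=K^{-1}\sum_{a=1}^Kq_{l,a}(U)$. By (\ref{incl}), we have $q_{l,a}(U)\leq q_{l,a-1}(U')+1/K$. So if $U$ and $U'$ have the same $\Phi_1,\ldots,\Phi_K$, then $|q_l(U)-q_l(U')|\leq2/K$.

For $g$ as in the statement, put $U=W\cap gW$. Then $g^{-1}U\subset W$ and
\[
o_l(g)=q_l(U)-q_l(g^{-1}U).
\]
It suffices to classify $g$ by the sets $\Phi_a(U)$ and $\Phi_a(g^{-1}U)$. Their sizes are bounded in terms of $\delta$, and $|\mathcal X|\leq(K+1)N$.
\end{proof}

For the rest of this section, let $0\leq\theta\leq1$ and $0<\gamma\leq1$. We consider finitely many distinct $z_i\in\K\setminus\Q$ with the following properties.
\begin{enumerate}
\item[(a)] We have $o_v(z_i)\geq0$ for $v\in S$. There is $q_i\neq0$ such that $q_i$ and $q_iz_i$ are integral and $\sum_vo_v(q_i)\geq-\theta$.
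\item[(b)] There are $a_{v,i}\in\K$ and $w_{v,i}\geq0$ with $o_v(z_i-a_{v,i})\geq w_{v,i}$. For each $v$, the $a_{v,i}$ take at most three values.
\item[(c)] Each $w_{v,i}$ is a multiple of $\gamma/(2s)$, and $2\theta+\gamma\leq\sum_vw_{v,i}\leq3$.
\end{enumerate}
For a set $J$ of indices, let $\rk J$ be the transcendence degree of $\Q(z_i:i\in J)$. It is positive for nonempty $J$, since $\Q$ is algebraically closed in $\K$.

\begin{lem}\label{indep}
Let $c_v\geq0$ for $v\in S$. If $\sum_v\min(w_{v,i},c_v)\geq2\theta+\gamma/2$ for all $i\in J$, then $\rk J\leq144\gamma^{-2}\sum_vc_v$.
\end{lem}
\begin{proof}
We may assume that the $z_i$, $i\in J$, are algebraically independent. Put $j=|J|$ and $w'_{v,i}=\min(w_{v,i},c_v)$. Let $W$ be spanned by the $2^j$ multilinear monomials in the $z_i$.

Fix $v$. Divide $J$ into at most three groups according to $a_{v,i}$, and order each group by decreasing $w'_{v,i}$. For $I\subset J$ we use the familiar bracket matching. Running through a group, we match each $i\in I$ with the latest earlier unmatched index $i'\notin I$, if there is one. Put
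\[
f_I=\prod_{i\in I\text{ matched}}(z_i-z_{i'})\prod_{i\in I\text{ unmatched}}z_i.
\]
Every monomial of $f_I$ other than $\prod_{i\in I}z_i$ arises by replacing indices with earlier ones. So the $f_I$ form a basis of $W$. Moreover, $o_v(f_I)$ is at least the sum of $w'_{v,i}$ over the matched $i\in I$.

Choose $I$ uniformly at random. Among the first $a$ indices of a group, the number of unmatched members of $I$ is the maximum of a simple random walk with $a$ steps. By the reflection principle, its mean is at most $\sqrt a$. Let $a(\tau)$ count the members of the group with $w'_{v,i}\geq\tau$. Then the group contributes at least
\[
\int_0^{c_v}\left(\tfrac12a(\tau)-\sqrt{a(\tau)}\right)d\tau
\]
to the mean of $o_v(f_I)$.

By Lemma \ref{SD} for $(\prod q_i)W$, the sum of these means over $v$ is at most $j\theta$. Summing over all places and groups, and using the Cauchy-Schwarz inequality, we get
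\[
\frac{\gamma j}4\leq\sum\int_0^{c_v}\sqrt{a(\tau)}\,d\tau\leq\Big(3\sum_vc_v\Big)^{1/2}(3j)^{1/2}.\qedhere
\]
\end{proof}

\begin{lem}\label{classes}
Let $0<\delta<1$, and let $J$ have $M\geq1$ elements and rank $j$. There are $b_v\geq0$ with $\sum_vb_v\leq8j$ for which the following holds. At least $3M/4$ of the indices can be divided into at most $(2s)^{C(\gamma,\delta)}$ classes so that, for $i,k$ in one class and all $v\in S$,
\[
o_v(z_k-a_{v,i})\geq(1-\delta)w_{v,i}-\delta b_v.
\]
\end{lem}
\begin{proof}
Let $W(\mathbf d)$ be the $\Q$-span of the monomials of degree at most $d_i$ in each $z_i$, $i\in J$. Its dimension is the Hilbert function of a $j$-dimensional subvariety of $(\PP^1)^M$. So for large $d_i$ it is a polynomial of total degree $j$, whose leading form has nonnegative coefficients.

Take $W=W(N,\ldots,N)$, where $N$ is a large multiple of $32j$. Euler's identity for the leading form gives
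\[
\sum_{i\in J}\big(\dim(W+z_iW)-\dim W\big)\leq\frac{2j}N\dim W.
\]
Put $T=MN/(8j)$, a multiple of $4$. At least $3M/4$ indices satisfy
\begin{equation}\label{Fol}
\dim(W+z_iW)-\dim W\leq\frac{\dim W}T.
\end{equation}
Let $Tb_v$ be the mean of $o_v$ over an adapted basis of $W$. Lemma \ref{SD} for $(\prod q_i)^NW$ gives $\sum_vb_v\leq MN/T=8j$.

Let $Z$ be an indeterminate and $\widetilde W=\bigoplus_{0\leq c<T}WZ^c\subset\K(Z)$. If (\ref{Fol}) holds, then $\widetilde W\cap(Z-z_i)\widetilde W$ has codimension at most $2\dim W$ in $\widetilde W$. Iterating, we see that $g_i=(Z-z_i)^{T/4}$ satisfies $\dim(\widetilde W\cap g_i\widetilde W)\geq\frac12\dim\widetilde W$.

There are at most $18s^2/\gamma$ triples $(v,a,\rho)=(v,a_{v,i},w_{v,i})$ with $\rho>0$. To each we attach the Gauss valuation of $\K(Z)$ given by
\[
o\Big(\sum_cf_c(Z-a)^c\Big)=\min_c\big(o_v(f_c)+c\rho\big).
\]
Since $o_v(a)\geq0$, it is nonnegative on $\widetilde W$. Put $B=T(4b_v+2\rho)$. If $f\in\widetilde W$ has $o(f)\geq B$, then all its coefficients as a polynomial in $Z$ have $o_v\geq T(4b_v+\rho)$. By the definition of $b_v$, they lie in a subspace of $W$ of dimension at most $\frac14\dim W$.

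So Lemma \ref{finger} applies to $\widetilde W$, and we use it with $\delta/16$. Since $o(g_k)=\frac T4\min(\rho,o_v(z_k-a))$, this minimum varies by at most $\delta(b_v+\rho)$ within a class. For the triple belonging to $i$, it equals $\rho$ at $k=i$. The lemma follows; for $w_{v,i}=0$ its inequality is trivial.
\end{proof}

Put $\ell_v(J)=\min_{i,k\in J}o_v(z_i-z_k)\geq0$ and $\Lambda(J)=\sum_v\ell_v(J)$. Then $\Lambda(J)=\infty$ if $|J|=1$. If $|J|\geq2$, the product formula for $q_iq_k(z_i-z_k)$ gives $\Lambda(J)\leq2\theta$.

\begin{lem}\label{gap}
Every nonempty $J$ has a subset $J'$ with $|J'|\geq(2s)^{-C(\gamma)}|J|$ and $\Lambda(J')\geq\Lambda(J)+\gamma/4$.
\end{lem}
\begin{proof}
Lemma \ref{indep} with $c_v=3$ gives $\rk J\leq432s/\gamma^2$. Replace $J$ by a nonempty subset maximizing the ratio of size to rank. This divides $|J|$ by at most $432s/\gamma^2$ and does not decrease $\Lambda$. We may assume that $M=|J|\geq2$.

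Put $j=\rk J$, and apply Lemma \ref{classes} with $\delta=\gamma^3/12000$. Put $c_v=\ell_v(J)+\delta b_v$, so that $\sum_vc_v\leq2\theta+8\delta j$. Let $J_0$ consist of the $i\in J$ with $\sum_v\min(w_{v,i},c_v)\geq2\theta+\gamma/2$.

If $J_0$ is nonempty, then $\gamma\leq16\delta j$, and hence $\sum_vc_v\leq40\delta j/\gamma$. Lemma \ref{indep} gives $\rk J_0\leq5760\delta j/\gamma^3\leq j/2$. By maximality, $|J_0|\leq M/2$.

Thus some class contains a set $J'$ of at least $\frac14M(2s)^{-C(\gamma,\delta)}$ indices outside $J_0$. Take $i\in J'$. By Lemma \ref{classes}, and since $\ell_v(J')\geq\ell_v(J)$,
\[
\ell_v(J')-\ell_v(J)\geq(w_{v,i}-c_v)_+-\delta w_{v,i}.
\]
As $i\notin J_0$, the sum of the right side over $v$ is at least $\gamma/2-3\delta\geq\gamma/4$.
\end{proof}

\section{Cross-ratios and solutions of different sizes}

Fix three roots $\alpha_1,\alpha_2,\alpha_3\in\PP^1(\overline{\Q})$ of $F$. They generate a field $L$ of degree at most $n^3$. Let $\lambda$ be the M\"obius transformation taking them to $0,1,\infty$. Its values at the solutions of (\ref{TM}) do not change when $F$ is replaced by an equivalent form. Implied constants in this section are absolute.

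\begin{lem}\label{cross}
Let $z,z'$ be solutions, represented by primitive integer vectors $P,P'$. Then
\begin{enumerate}
\item[(i)] $-\sum_{w|S}d_w\log\dist_w(z,\{\alpha_1,\alpha_2,\alpha_3\})\geq2h(z)+h(\lambda(z))-O(1)$;
\item[(ii)] $-\sum_{w|S}d_w\log\dist_w(\lambda(z),\{0,1,\infty\})\geq3h(\lambda(z))-3h(\lambda(z'))-O(1)$;
\item[(iii)] if $z\neq z'$, the part of $[P,P']$ prime to $S$ is at most $H(\lambda(z))H(\lambda(z'))$.
\end{enumerate}
\end{lem}
\begin{proof}
Represent $\alpha_a$ by a vector $A_a$. Put $N_1=[P,A_1][A_2,A_3]$, and define $N_2,N_3$ cyclically. Then $N_1+N_2+N_3=0$ and $\lambda(z)=-N_1/N_3$. At a place $w$, put $e_a=\dist_w(P,A_a)$ and $g_1=\dist_w(A_2,A_3)$, again cyclically. If $w\nmid S$, then $F(P)$ is a unit, so all $e_a=1$ by Gauss's lemma.

We have $|N_a|_w=e_ag_a\|P\|_w\prod_b\|A_b\|_w$. Together with (\ref{PF}), this gives
\[
2h(z)+h(\lambda(z))=\sum_wd_w\log\frac{\max_ae_ag_a}{e_1e_2e_3}+O(1).
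\]
If $e_1\leq e_2\leq e_3$, the triangle inequality gives $\max e_ag_a\leq e_2e_3$, with an extra factor $2$ for infinite $w$. This proves (i).

For $w\nmid S$, the distances from $\lambda(z)$ to $0,1,\infty$ are the numbers $g_a/\max_bg_b$, which do not depend on $z$. Sum (\ref{PF}) over these three points. The places $w\nmid S$ contribute at most $3h(\lambda(z'))+O(1)$. At any place, the product of the three distances equals their minimum, up to a bounded factor for infinite $w$. This proves (ii).

Finally,
\[
N_1(P)N_3(P')-N_3(P)N_1(P')=\pm[P,P'][A_1,A_2][A_2,A_3][A_3,A_1].
\]
So for $w\nmid S$ we have
\[
\dist_w(\lambda(z),\lambda(z'))=\dist_w(z,z')\frac{g_1g_2g_3}{(\max g_a)^2}\leq\dist_w(z,z'),
\]
and (iii) follows from (\ref{PF}).
\end{proof}

\begin{lem}\label{normal}
Let $\eta$ exceed a suitable absolute constant, and let $z_1,\ldots,z_m$, $m\geq3$, be distinct solutions with $h(\lambda(z_i))\leq\eta$. After passing to an equivalent form, we have $z_1=\infty$ and $h(z_i)\leq11\eta$ for all $i$.
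\end{lem}
\begin{proof}
Move $z_1$ to $\infty$ by $\mathrm{SL}_2(\Z)$. The denominator of $z_i$ is then $\pm[P_1,P_i]$. By Lemma \ref{cross}(iii), we can multiply $z$ by an element of $\Z_S^*$ so that $h(z_3-z_2)\leq4\eta+O(1)$. We can then translate by an element of $\Z_S$ so that $h(z_2)\leq2\eta+O(1)$. For $i\geq4$, the number $(z_i-z_2)/(z_3-z_2)$ is a cross-ratio of four values of $\lambda$, so its height is at most $4\eta+O(1)$. Hence $h(z_i)\leq10\eta+O(1)$.
\end{proof}

\begin{lem}\label{one}
For $\eta\geq\eta_0(S)$, at most $1+134n^3(2s)^{C(1/66)}$ solutions satisfy $\eta/2<h(\lambda(z))\leq\eta$, where $C(1/66)$ is the constant of Theorem \ref{thm3}.
\end{lem}
\begin{proof}
We may assume that there are at least three such solutions. Normalize them by Lemma \ref{normal} and discard $\infty$. For each $v\in S$, choose a place $w(v)$ above $v$ at random, with probability $d_w\geq n^{-3}$. For a solution $z$, put
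\[
X=-\sum_{v\in S}\log\dist_{w(v)}(z,\{\alpha_1,\alpha_2,\alpha_3\}).
\]
Then $0\leq X\leq n^3\,\mathbb EX$, and $\mathbb EX\geq2h(z)+\eta/3$ by Lemma \ref{cross}(i). Since $h(z)\leq11\eta$, we have $2h(z)+\eta/6\leq\frac{133}{134}\mathbb EX$. Hence $X\geq2h(z)+\eta/6$ with probability at least $1/(134n^3)$.

For some choice of places, this inequality therefore holds for that proportion of the solutions. We apply Theorem \ref{thm3} to them, with $Q=e^{11\eta}$ and $\eps=1/66$.
\end{proof}

To count the ranges of $\eta$ we use Evertse's form of Roth's lemma \cite[Theorem 3]{Ev95}. For $m\geq2$, it gives a constant $c(m)$ with the following property. Let $G\in\Z[X_1,\ldots,X_m]$ be nonzero and of degree at most $M_i$ in $X_i$, where $M_i\geq2m^3M_{i+1}$. Let the $\lambda_i$ be algebraic, with $M_ih(\lambda_i)\geq c(m)(M_1+h(G))$. Then some derivative of $G$, of order $(b_i)$ with $\sum b_i/M_i\leq1$, does not vanish at $(\lambda_i)$.

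In the next proof the weights differ from one variable to the next. That Roth's method allows this is known; see Stephan \cite{Ste} and the references there.

\begin{lem}\label{scales}
Put $q=n^3s$ and $m=1600q^2$. There are no solutions $z_0,\ldots,z_m$ for which the numbers $h_i=h(\lambda(z_i))$ satisfy $h_0\geq\eta_1(q)$ and $h_i\geq4m^3h_{i-1}$ for $1\leq i\leq m$.
\end{lem}
\begin{proof}
Suppose that there are, and put $\lambda_i=\lambda(z_i)$. At most $q$ places $w$ lie above $S$. By Lemma \ref{cross}(ii) with $z'=z_0$, for $i\geq1$ we can find $\tau_{w,i}\in\{0,1,\infty\}$ and $u_{w,i}\geq0$ with
\[
-d_w\log\dist_w(\lambda_i,\tau_{w,i})\geq u_{w,i}h_i,\qquad\sum_{w|S}u_{w,i}=\tfrac52.
\]
Put $\rho_w=(q\sum_iu_{w,i}^2)^{1/2}$. Then $\sum_w\rho_w\leq\frac52q\sqrt m=m/16$.

Let $\Delta$ be very large and $M_i=\lceil\Delta/h_i\rceil$. We seek an integral form $G$ of degree $M_i$ in each pair $(X_i,Y_i)$. For each $w$, make a unimodular change of each pair so that its first coordinate is $X_i$, $X_i-Y_i$ or $Y_i$, whichever vanishes at $\tau_{w,i}$. Let $j_i$ be the exponent of that coordinate. We require that only monomials with
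\[
\sum_iu_{w,i}\frac{j_i}{M_i}\geq\frac12\sum_iu_{w,i}-\rho_w
\]
occur. By Chebyshev's inequality, this excludes at most a proportion $1/(4q)$ of the monomials for each $w$. Since $\sum M_i\leq2M_1$, Siegel's lemma gives a nonzero $G$ with coefficients $e^{O(M_1)}$.

If $\eta_1(q)$ is large, Roth's lemma applies. Let $G^*$ be the resulting divided derivative, which also has integer coefficients $e^{O(M_1)}$. Differentiation lowers $j_i$ by at most $b_i$, and $\sum_{w,i}u_{w,i}b_i/M_i\leq5/2$. Using $h_i\geq\Delta/M_i$, the product formula for $G^*(\lambda_1,\ldots,\lambda_m)\neq0$ yields
\[
0\leq\sum_iM_ih_i+O(M_1)-\Delta\Big(\frac{5m}4-\frac m{16}-\frac52\Big).
\]
Dividing by $\Delta$ and letting $\Delta\to\infty$, we get $3m/16-5/2\leq O(1/h_1)$, a contradiction.
\end{proof}

\section{Parametric families and Vojta's inequality}\label{sec6}

We need only the following consequence of Vojta's truncated inequality. It is obtained from \cite[Theorem 3.2]{PN} by taking the big divisor there to be $K_X+B$.

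\begin{enumerate}
\item[(V)] Let $X$ be a smooth projective variety over $\Q$, and $B$ a normal crossings divisor with $K_X+B$ big. Fix an integral model and an ample height $h$. Then there is a constant $c$ such that $h(P)\leq c(1+\sum_p\log p)$ for all $P\in X(\Q)$ outside a proper closed subset. The sum is over the primes at which $P$ meets $B$.
\end{enumerate}

\begin{lem}\label{Laurent}
Let $D,x_1,\ldots,x_5\in\C[t,t^{-1}]$. Suppose that $D$ has at least two terms, and that the $u_i=x_i^2+D$ are distinct nonzero monomials. Then, after replacing $t$ by $t^2$, we have $D=-A^2-B^2$ for monomials $A,B$, and up to sign the $x_i$ are five of
\begin{equation}\label{six}
A,\quad B,\quad A+B,\quad A-B,\quad A+\frac{B^2}{2A},\quad B+\frac{A^2}{2B}.
\end{equation}
\end{lem}
\begin{proof}
After the substitution and division by the square of a monomial, $D$ is a polynomial of degree $2d>0$ with $D(0)\neq0$, and $u_i=v_i^2$ for monomials $v_i$. Let $e_i$ be the exponent of $u_i$. Let $R$ be the polynomial part of $\sqrt{-D}\in\C((1/t))$. If $e_i\leq d$, we may choose the sign of $x_i$ so that
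\[
x_i=\sqrt{-D}+O(t^{e_i-d})\quad\text{at }t=\infty.
\]

If $e_i=d$, then $x_i$ is a polynomial, $x_i-R$ is constant, and $x_i(0)^2=-D(0)$. This allows at most two indices.

If $0\leq e_i<d$, then $x_i=R$.

If $e_i<0$, choose the sign of $v_i$ so that it is the lowest term of $x_i$. Then $x_i-v_i=-D/(x_i+v_i)$ vanishes at $0$, and so equals $R$. Hence $D=-R(R+2v_i)$, which determines $v_i$.

Thus at most two indices have $e_i<d$. If two do, then $R^2+D=-2Rv_i$ is a monomial, so $R$ is a monomial and $D$ is a binomial. The same holds for $e_i>d$, by the symmetry $t\mapsto1/t$. Five indices therefore force $D=-A^2-B^2$, with $A$ of degree $d$ and $B$ constant. Now $R=\pm A$, and the cases above, with their symmetric ones, give (\ref{six}).
\end{proof}

Let $U\subset\mathbb A^6$ be the open set with coordinates $(x_1,\ldots,x_5,D)$ defined by $u_1\cdots u_5(u_1+1)\neq0$, where $u_i=x_i^2+D$. Call a point \emph{admissible} if it is real, $D\neq0$, and the $u_i$ are positive and distinct.

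We write $\bar\kappa$ for the logarithmic Kodaira dimension, and use three known facts.
\begin{enumerate}
\item[(1)] If $0\leq\bar\kappa(V)<\dim V$, then some smooth variety, proper and birational over $V$, has a fibration whose very general fibres have positive dimension and $\bar\kappa=0$. A variety with a generically finite map into a torus has $\bar\kappa\geq0$ \cite[Chapter 11]{Iit}.
\item[(2)] For a fibration in curves, $\bar\kappa$ of the total space is at least the sum of those of the base and of the general fibre \cite{Ka77}.
\item[(3)] If $\Gamma$ is smooth with $\bar\kappa(\Gamma)=0$, its quasi-Albanese map $\Gamma\to G$ is dominant with irreducible general fibre \cite{Ka81}. If $\dim G=\dim\Gamma$, this map is proper outside a subset of $G$ of codimension at least two \cite{MPT}.
\end{enumerate}

\begin{lem}\label{general}
Let $V\subset U$ be a closed irreducible subvariety of positive dimension in which the admissible points are Zariski dense. Then $\bar\kappa(V)=\dim V$.
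\end{lem}
\begin{proof}
Let $\pi=(u_1,\ldots,u_5):U\to\mathbb G_m^5$. A fibre on which the $u_i$ are distinct is an irreducible curve. It is a $(\Z/2)^5$-cover of the $D$-line with six branch points, so its genus is $17$. By (1) and (2), a subvariety on which the $u_i$ are generically distinct has $\bar\kappa\geq0$, and equality forces $\pi$ to be generically finite on it.

Suppose that $\bar\kappa(V)<\dim V$, and let $\Gamma$ be a very general fibre as in (1). Then $\pi$ is generically finite on $\Gamma$, and it factors through the quasi-Albanese map $\Gamma\to G$. By (3), this map is birational, and $G$ is a torus since it maps to $\mathbb G_m^5$ with finite fibres. By the properness in (3), regular functions on $\Gamma$ descend to $G$. So $\Gamma\to U$ factors through a nonconstant morphism $G\to U$. As $u_1$ and $u_1+1$ are both units on $G$, the function $u_1$ is constant.

Through a general point of $G$, take a translate of a one-parameter subgroup on which this morphism is not constant. On it $D$ is nonzero. Also $D$ is not a monomial: otherwise the squares $u_i-D$ could not be binomials, so every $u_i/D$, and then every coordinate, would be constant. Thus Lemma \ref{Laurent} applies.

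Consider the points of $V$ at which $D=-A^2-B^2$ and the $\pm x_i$ are five of (\ref{six}), for some $A,B\in\C^*$. They form a dense constructible set, which therefore contains an admissible point. At that point one of $A,B$, say $A$, occurs among the $\pm x_i$. So $A$ is real and $-B^2=u_i>0$. One of $A\pm B$ also occurs, so $B$ is real. This is a contradiction.
\end{proof}

\section{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that infinitely many $D$ of one sign give $m$ solutions. Apply Lemma \ref{quad}, and discard one member of the coinciding pair if there is one. Apply Lemma \ref{lin} with $R=\{p_1,\ldots,p_r\}$ if $D>0$, and with $R=S$ if $D<0$. We obtain $m\leq3|R|-1$, which gives the first two bounds.

Now let $r=2$, $D>0$ and $m=5$. Then there must have been a coinciding pair, so one of the four remaining vectors, $y_k$, lies in $Y_\infty(1)$. Two of the four, say $y_1$ and $y_2$, have weight $1$ at both primes. Let $U$ be spanned by $y_1,y_2,y_k$. Each of the three places of $S$ contributes at least $1$ to the left side of (\ref{design}). Hence $\dim U=3$. But $y_k$ has weight at least $1$ at one of the primes, and this prime then contributes at least $2$. So the left side is at least $4$, a contradiction.
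\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that there are $m$ solutions along a sequence $Q_\nu\to\infty$, with sets $\mathcal A_v$ depending on $\nu$. They define distinct $z_1,\ldots,z_m\in\K$. It suffices to prove that $m\leq(2s)^{C(\eps)}$.

For each $v$ and $i$, at most one integer $c$ has $o_v(z_i-c)>0$. So after a fixed substitution $z\mapsto1/(z-c)$, which changes heights and distances by bounded factors, we have $o_v(z_i)\geq0$ throughout. The denominator $q_i$ of $z_i$ then satisfies $\sum_vo_v(q_i)=-\theta_i$, where $\theta_i=\lim h(z_i)/\log Q\in[0,1]$.

Put $w_{v,i}=-\lim\log\dist_v(z_i,\mathcal A_v)/\log Q\in[0,\infty]$, so that $\sum_vw_{v,i}\geq2\theta_i+\eps$. For each $v$, group the indices by the nearest point of $\mathcal A_v$. Let $a_{v,i}$ be a fixed $z_k$ of maximal weight in the group of $i$. Then property (b) of Section 4 holds.

Keep a proportion at least $\eps/9$ of the indices, with $\theta-\eps/8\leq\theta_i\leq\theta$ for some $\theta\leq1$. Decrease their weights to have sum $2\theta+3\eps/4$, and round down to multiples of $\eps/(4s)$. Then (a), (b) and (c) hold with $\gamma=\eps/2$. Two distinct constants cannot have positive weight in one group, so at most $3s$ of the $z_i$ lie in $\Q$. We discard them.

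If any indices remain, apply Lemma \ref{gap} to them $\lfloor8/\gamma\rfloor+1$ times. The resulting set has $\Lambda>2$, and so has only one element. Hence $m\leq(2s)^{C(\eps)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\eta$ large in terms of $S$ and $n$, and fix a triple of roots. By Lemma \ref{scales} and a greedy choice, the values $h(\lambda(z))\geq\eta$ lie in at most $m=1600n^6s^2$ intervals of the form $[T,4m^3T)$. These are covered by $O(m\log m)$ ranges of the kind in Lemma \ref{one}. Summing over the triples, we find that at most $(ns)^{O(1)}$ solutions have $h(\lambda(z))\geq\eta$ for some triple.

Suppose that there are three further solutions $z_1,z_2,z_3$. By Lemma \ref{normal}, we may assume that they lie in a finite set depending only on $\eta$, and that $z_1=\infty$. For every triple, the numbers $\lambda(z_i)$ have bounded degree and height, so they lie in a finite set by Northcott's theorem. Since three values determine $\lambda$, all roots of $F$ lie in a finite set depending only on $S$ and $n$. The roots determine $F$ up to a rational factor, and $F(1,0)\in\Z_S^*$ determines this factor up to $\Z_S^*$. So $F$ lies in one of finitely many classes.
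\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Suppose that no such $C$ exists. Then there is a sequence of equations (\ref{RN}), each with five solutions, such that $\log|D|/\log\Pi\to\infty$, where $\Pi=p_1\cdots p_r$. Write $u_1=uy^2$ with $u\mid\Pi$. The point
\[
P=(x_1/y,\ldots,x_5/y,D/y^2)\in U(\Q)
\]
is admissible and is integral on $U$ at all primes not dividing $2\Pi(u+1)$. Its height is at least $\log|D|-O(1)$, since $\gcd(D,y^2)\leq4$.

Pass to a subsequence whose Zariski closure $V$ in $U$ is minimal. Then $V$ is geometrically irreducible and of positive dimension, and each proper closed subset contains only finitely many terms. Choose a smooth projective $X$ and a normal crossings divisor $B$ over $\Q$, with a proper birational morphism $X\setminus B\to V$. By Lemma \ref{general}, $K_X+B$ is big.

All but finitely many of the points $P$ lift to $X(\Q)$. The morphism extends to a proper morphism of models outside a fixed finite set of primes. So the lifts meet $B$ only at these primes and at divisors of $2\Pi(u+1)$. Now (V) gives $\log|D|\ll\log\Pi$, which is a contradiction.
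\end{proof}

\end{document}
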